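\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\GHD}{\mathrm{GHD}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\srank}{srank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\KL}{KL}

\title{A Nearly Linear Lower Bound for the Approximate Sign-Rank\\ of Large-Margin Halfspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
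Data separated with a constant margin in $\R^d$ can be mapped at random to a space of constant
dimension, at the price of a small classification error. How far a \emph{deterministic} feature
map can reduce the dimension is much less clear. The smallest achievable dimension is called the
approximate sign-rank, and the known bounds place it between $\sqrt{d/\log d}$ and $d$.
In this paper, we prove that it is at least of order $d/\log\log d$, for every fixed margin and
every fixed error below $1/2$. No regularity or precision assumption is made on the feature map,
and the bound already holds for the Gap Hamming Distance matrix. The problem is thus settled up to
a factor $\log\log d$, which we do not remove. The proof has two ingredients. The first is a
quadratic majorant for the disagreement of halfspaces, valid on a large subset of any point set.
The second is a sign-pattern bound for a class of gradients, which lets us correlate a random
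concept with a random point without increasing that majorant.
\end{abstract}

\section{Introduction}
Many classification methods first map the data to a Euclidean space and then look for a separating
hyperplane. The dimension of this feature space determines the memory and the running time of the
method, so one would like it to be small. Halfspaces with a margin are the basic test case. Their
sample complexity does not depend on the ambient dimension $d$, and it is natural to ask whether the
same can be true of the number of features. The existing answers fall into two groups.

In the first group, the feature map is random. After a Johnson--Lindenstrauss projection to
$\mathcal{O}(\gamma^{-2}\log(1/\epsilon))$ dimensions, a distribution with margin $\gamma$ is
classified by a halfspace with expected error $\epsilon$ \cite{AV}. Probabilistic notions of
dimension built on this observation are studied in \cite{KMS,CMW}.

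In the second group, one map is fixed in advance and must serve all distributions. If no error is
allowed, the smallest dimension is the sign-rank \cite{PS,Forster,BES}. Using the Borsuk--Ulam
theorem, \cite{HHM} shows that a margin does not reduce the sign-rank of halfspaces, and
\cite{FHV} obtains an asymptotically sharp bound on the Boolean cube. A related line of work shows
that the total classes which extend large-margin halfspaces have unbounded Littlestone and VC
dimension \cite{AHHM,BHHLT,BKT}.

These two groups differ in two respects at once, since the random map is also allowed to make
errors. To isolate the role of randomness, Chornomaz, Moran and Waknine \cite{CMW} introduced the
\emph{approximate sign-rank}, in which the map is deterministic but an error $\epsilon$ is tolerated.

\subsection{Related works and contributions}
For large-margin halfspaces, \cite{CMW} proves a lower bound of order $\min\{1/\epsilon,d\}$ on the
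approximate sign-rank. This bound does not grow with $d$ when $\epsilon$ is fixed. Bindua, Hatami,
Karimi and Robere \cite{BHKR} show that a small approximate sign-rank forces a large monochromatic
rectangle, and deduce the lower bound $\Omega(\sqrt{d/\log d})$. To our knowledge this is the best
previous result, while the identity map gives the upper bound $d$.
\textbf{The following question was left open. If a constant error is allowed, can a deterministic
feature map reduce the dimension of large-margin classification substantially, say to $\sqrt d$ or
to $d/\log d$?}
We show that it cannot.

Our starting point is an idea from the analysis of the deep Ritz method by Duan, Jiao, Lai, Lu and
Yang \cite{DJLLY}. They have to control a class of gradients, to which Lipschitz contraction does
not apply. They observe that the gradient is again piecewise polynomial in the parameters, so its
complexity can be bounded by counting sign patterns, however large the coefficients are. We apply
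this idea to the discrete gradient of a majorant of the classification rule, with the feature vector
in the role of the parameters. Our contributions are as follows.
\begin{itemize}
\item We prove an approximation theorem for halfspaces. Given any finite point set in $\R^r$ and any
distribution on halfspaces, there is a subset of relative size $\exp(-\mathcal{O}(r\log\log r))$ on
which the event that a halfspace departs from a fixed sign is majorized by a quadratic polynomial of
small mean, in $r$ new coordinates (Theorem \ref{thm:app}).
\item We bound the complexity of the gradients of any family of quadratic polynomials in $r$
variables. We deduce that, if $r$ is a small multiple of $d$, a random concept can be made strongly
correlated with a random point without increasing the mean of the polynomial
(Theorem \ref{thm:sta}).
\item Combining the two, we prove that for all fixed $\gamma\in(0,1)$ and $\epsilon<1/2$ the
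approximate sign-rank of halfspaces with margin $\gamma$ in $\R^d$ is
\[
\Omega\Big(\frac{d}{\log\log d}\Big),
\]
both on the sphere and on the Boolean cube (Theorem \ref{thm:main}). This is optimal up to the
factor $\log\log d$. Whether the true order is $d$ remains open.
\end{itemize}
Several other ingredients are adapted from earlier work. The sampling argument goes back to Clarkson
and Shor \cite{CS}, see also \cite{GW}, and its use for leverage scores appears in \cite{CLMMPS}.
The count of leading indices is a form of the count of types in tropical convexity \cite{DS}, and
the covering argument is Dudley's \cite{Dudley}. Building a coupling by adding a drift and paying
for it in relative entropy is in the spirit of Marton \cite{Marton} and Lehec \cite{Lehec}.

Section 2 contains the definitions and the published results that we use. Section 3 proves the lower
bound. Section 4 discusses what remains open.

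\section{Preliminaries}
Let $\gamma\in(0,1)$. A unit vector $w\in\R^d$ defines a partial concept on the unit sphere by
\[
c_w(x)=\sign\ip{w}{x}\quad\text{if }|\ip{w}{x}|\ge\gamma,
\]
and $c_w(x)$ is undefined otherwise. We denote this class by $\mathcal{H}^d_\gamma$. The Gap Hamming
Distance class $\GHD^d_\gamma$ is defined in the same way for $w,x\in\{\pm1\}^d$, with $c_w(x)$
defined when $|\ip{w}{x}|\ge\gamma d$.

\begin{Definition}
A map $\phi$ from the domain of a partial class $\mathcal{C}$ to $\R^r$ is an
\emph{$\epsilon$-representation} if, for every $c\in\mathcal{C}$ and every finitely supported
distribution $\mathcal{D}$ on the points where $c$ is defined, some $u\in\R^r$ satisfies
\[
\Pr_{x\sim\mathcal{D}}\big[c(x)\ip{u}{\phi(x)}\le0\big]\le\epsilon .
\]
The \emph{approximate sign-rank} $\srank_\epsilon(\mathcal{C})$ is the least $r$ for which an
$\epsilon$-representation exists.
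\end{Definition}
Allowing affine halfspaces, or assigning a fixed label to the value $0$, changes this number by at
most one. Dividing the vertices of the cube by $\sqrt d$, and using the identity map, we get
\begin{equation}\label{eq:trivial}
\srank_\epsilon(\GHD^d_\gamma)\le\srank_\epsilon(\mathcal{H}^d_\gamma)\le d .
\end{equation}
It therefore suffices to work on the cube.

\begin{Lemma}\label{lem:minimax}
Let $r=\srank_\epsilon(\GHD^d_\gamma)$. There are a map $\phi:\{\pm1\}^d\to\R^r$ and finitely
supported probability measures $\mu_w$ on $\R^r$, $w\in\{\pm1\}^d$, such that
\begin{equation}\label{eq:mixed}
\mu_w\{u:\sign\ip{u}{\phi(x)}=c_w(x)\}\ge1-\epsilon\quad\text{whenever }|\ip{w}{x}|\ge\gamma d .
\end{equation}
Moreover, $\ip{u}{\phi(x)}\ne0$ for every $x$ and every $u$ in the support of some $\mu_w$.
\end{Lemma}
\begin{proof}
For fixed $w$, halfspaces have finitely many error patterns on the cube, so the minimax theorem
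gives $\mu_w$. Property \eqref{eq:mixed} rests on finitely many strict inequalities. It is preserved
if we first perturb the vectors $\phi(x)$ so that none is zero, and then perturb the vectors $u$
generically.
\end{proof}

We write $|\cdot|$ for the Euclidean norm and for cardinality, and $\log$ for the natural logarithm.
We use the following three results.

\begin{Proposition}[Warren \cite{Warren}; see {\cite[Section 5]{Alon}} for this form]\label{prop:warren}
Let $p_1,\dots,p_m$ be real polynomials of degree at most $q$ in $k\le m$ variables. Then
$(\sign p_1,\dots,\sign p_m)$ takes at most $(8eqm/k)^k$ values in $\{-1,0,1\}^m$.
\end{Proposition}

\begin{Proposition}[Talagrand \cite{Talagrand}]\label{prop:tal}
Let $x$ be uniform on $\{\pm1\}^n$, and let $K\subset\R^n$ be a closed convex set with
$\Pr[x\in K]\ge1/2$. Then $\E\exp(\dist(x,K)^2/16)\le2$.
\end{Proposition}

\begin{Proposition}[Gibbs variational principle; see \cite{BLM}]\label{prop:gibbs}
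For probability measures $\mathbb{P},\mathbb{Q}$ and a function $Z$ on a finite set,
$\E_{\mathbb{Q}}Z\le\KL(\mathbb{Q}\|\mathbb{P})+\log\E_{\mathbb{P}}e^Z$. In particular, if
$\mathbb{P}(A)\le e^{-t}$ with $t>0$, then
$\mathbb{Q}(A)\le(\KL(\mathbb{Q}\|\mathbb{P})+\log2)/t$.
\end{Proposition}

\section{Error Analysis}
We show that the error $\epsilon$ of a low-dimensional representation is close to $1/2$.
Let $\phi$ and $\mu_w$ be as in Lemma \ref{lem:minimax}, and put $\mu=2^{-d}\sum_w\mu_w$.

\begin{Definition}
Let $X$ be a finite set, let $\phi:X\to\R^r$, and let $\mu$ be a finitely supported probability
measure on $\R^r$. A \emph{quadratic certificate} on a nonempty set $X'\subset X$ consists of a map
$Y:X'\to\R^r$ and, for each $u$ in the support of $\mu$, a sign $s(u)$ and a nonnegative polynomial
$q_u$ of degree at most two on $\R^r$, such that
\begin{equation}\label{eq:cert}
\one\{\sign\ip{u}{\phi(x)}\ne s(u)\}\le q_u(Y(x))\qquad\text{for all }x\in X'.
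\end{equation}
\end{Definition}

Given a certificate on a subset $X'$ of the cube, choose $\sigma\in\{\pm1\}$ with
$\mu\{s(u)=\sigma\}\le1/2$, and define
\begin{equation}\label{eq:G}
G_w=\E_{u\sim\mu_{\sigma w}}\big[\one\{s(u)=\sigma\}+q_u\big].
\end{equation}
Each $G_w$ is a nonnegative polynomial of degree at most two. The next lemma splits the advantage
$1/2-\epsilon$ into three terms.

\begin{Lemma}\label{lem:dec}
Let $(x,w)$ be any random pair in $X'\times\{\pm1\}^d$, and let $w'$ be uniform on $\{\pm1\}^d$ and
independent of $x$. Then
\[
\frac12-\epsilon\le
\underbrace{\max_{x'\in X'}\E_{u\sim\mu}\,q_u(Y(x'))}_{\mathcal{E}_{app}}
+\underbrace{\E\,G_w(Y(x))-\E\,G_{w'}(Y(x))}_{\mathcal{E}_{sta}}
+\underbrace{\Pr[\ip{w}{x}<\gamma d]}_{\mathcal{E}_{mar}} .
\]
\end{Lemma}
\begin{proof}
If $\ip{w}{x}\ge\gamma d$, then $c_{\sigma w}(x)=\sigma$. By \eqref{eq:cert} and \eqref{eq:mixed},
\[
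G_w(Y(x))\ge\mu_{\sigma w}\{u:\sign\ip{u}{\phi(x)}=\sigma\}\ge1-\epsilon .
\]
Since $G_w\ge0$, we get $\E\,G_w(Y(x))\ge1-\epsilon-\mathcal{E}_{mar}$. On the other hand, the
average of $\mu_{\sigma w'}$ is $\mu$, so $\E\,G_{w'}(Y(x))\le1/2+\mathcal{E}_{app}$.
\end{proof}

The approximation error $\mathcal{E}_{app}$ is the price of replacing halfspaces by quadratic
polynomials. The statistical error $\mathcal{E}_{sta}$ comes from the dependence between the concept
and the point. The margin error $\mathcal{E}_{mar}$ is small only if this dependence is strong. We
first make $\mathcal{E}_{app}$ small, and then construct one pair $(x,w)$ that controls the other two
terms together.

\subsection{Approximation error}
This subsection concerns arbitrary points and halfspaces, and does not use the cube.

\begin{Theorem}\label{thm:app}
Let $\eta\in(0,1/5)$, let $X$ be a nonempty finite set, and let $\phi:X\to\R^r$. Let $\mu$ be a
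finitely supported probability measure on $\R^r$ with $\ip{u}{\phi(x)}\ne0$ for all $x\in X$ and all
$u$ in its support. Then there is a quadratic certificate on a set $X'\subset X$ with
\[
|X'|\ge e^{-C_\eta\,r\log\log(r+16)}|X|,\qquad
\max_{x\in X'}\E_{u\sim\mu}\,q_u(Y(x))\le5\eta ,
\]
where $C_\eta$ depends only on $\eta$.
\end{Theorem}

The difficulty is that the numbers $\ip{u}{\phi(x)}$ may have arbitrarily different magnitudes, and
a polynomial majorant is sensitive to rare large values. We first expand each $\ip{u}{\phi(x)}$ in a
basis in which no term usually exceeds the sum. We then show that $2r$ inequalities, valid at
\emph{every} point of a large set, control the relative sizes of the terms for most $u$.

We will shrink $X$ several times. A step has \emph{cost} $t$ if it keeps at least an $e^{-t}$
fraction of the current set. For example, we may fix a quantity that takes $N$ values at cost
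$\log N$. In the next three lemmas, $(U,\mu)$ is a finite probability space.

\begin{Lemma}\label{lem:sample}
Suppose that, for every $x\in X$ and every sample $S\in U^M$, some elements of $U$ are declared
\emph{exceptional} for $(x,S)$, in a way that does not depend on the order of $S$. Assume that, for
all $x$ and $u_0,\dots,u_M$, there are at most $m$ indices $i$ such that $u_i$ is exceptional for $x$
and the sample of the other $M$ elements. Then there is a sample $S$ such that, for at least half of
the points $x\in X$, the exceptional elements have measure at most $2m/M$.
\end{Lemma}
\begin{proof}
Draw $u_0,\dots,u_M$ independently from $\mu$. By symmetry, $u_0$ is exceptional for $x$ and
$(u_1,\dots,u_M)$ with probability at most $m/(M+1)$. Average over $x$, fix a sample for which the
average is at most $m/(M+1)$, and apply Markov's inequality.
\end{proof}

For $b\in(\R\cup\{-\infty\})^k$ with at least one finite entry and $t\in\R^k$, the \emph{leading
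index} $J(b,t)$ is the smallest $l$ that maximizes $b_l+t_l$.

\begin{Lemma}\label{lem:lead}
\textup{(i)} For fixed $b^1,\dots,b^m$, the vector $(J(b^i,t))_{i\le m}$ takes at most
$\binom{m+k-1}{k-1}$ values as $t$ ranges over $\R^k$.

\textup{(ii)} Let $b(u)$, $u\in U$, and $t(x)$, $x\in X$, be given. At cost $\mathcal{O}_\eta(k)$,
one can find a map $j:U\to\{1,\dots,k\}$ such that $\mu\{u:J(b(u),t(x))\ne j(u)\}\le\eta$ for every
remaining $x$.
\end{Lemma}
\begin{proof}
(i) We show that the vector is determined by how often each index occurs in it. Let $f$ and $f'$ be
the vectors for $t$ and $t'$, and assume that they have the same counts. For each $i$,
\[
b^i_{f(i)}+t_{f(i)}\ge b^i_{f'(i)}+t_{f'(i)},\qquad
b^i_{f'(i)}+t'_{f'(i)}\ge b^i_{f(i)}+t'_{f(i)} .
\]
When all these inequalities are added, the two sides are equal. Hence each of them is an equality.
Thus $f(i)$ and $f'(i)$ are both maximizers for $t$ and for $t'$, and minimality gives $f(i)=f'(i)$.

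(ii) Take a maximal set of points $x$ whose leading indices pairwise disagree on measure more than
$\eta$, and let $N$ be its size. With positive probability, $m=\lceil2\eta^{-1}\log N\rceil$
independent elements of $U$ distinguish all pairs. By (i), $N\le(e(m+k)/k)^k$. So $y=k^{-1}\log N$
satisfies $y\le1+\log(2+2y/\eta)$, and $y=\mathcal{O}_\eta(1)$. Every $x$ is within disagreement
$\eta$ of one of the $N$ points, and we fix that point.
\end{proof}

Let $I$ be a finite index set and let $\beta:X\to\R^I$. A \emph{link} is an inequality
$\beta_l-\beta_j\le\kappa$, which we view as an arc from $l$ to $j$ of weight $\kappa$. A
\emph{star} is a pair $(j,c)$ with \emph{center} $j\in I$ and $c\in(\R\cup\{\infty\})^I$. It
\emph{holds} at $x$ if $\beta_l(x)-\beta_j(x)\le c_l$ for all $l\in I$. A set of links
\emph{certifies} the star if, for each $l$ with $c_l<\infty$, it contains a walk from $l$ to $j$ of
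weight at most $c_l$. The empty walk has weight $0$. A certified star holds wherever the links hold.

\begin{Lemma}\label{lem:links}
Let $|I|=n$, $\xi\ge0$ and $\eta\in(0,1)$. Suppose that each $u\in U$ carries a star, and that at
every $x\in X$ the stars that hold have measure at least $1-\xi$. Then, at cost at most $Cn/\eta$,
one can find at most $2n$ links that hold at every remaining point and certify stars of measure at
least $1-\xi-\eta$. Here $C$ is an absolute constant.
\end{Lemma}
\begin{proof}
We use induction on $n$. If $n=1$, a star that holds is certified by the empty walk. Let $n\ge2$ and
$M=\lceil40n/\eta\rceil$. We remove a set $R$ of $\lceil n/4\rceil$ indices in two steps. A
\emph{false} star is one with center $j\notin R$, $c_j=-1$ and all other entries infinite. It never
holds, so links that hold at some point never certify it.

\emph{Step 1: removing $R$ as non-central indices.} Given a sample of stars $(j_i,c^i)$, $i\le M$,
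put
\[
\theta_l(x)=\min\{\beta_{j_i}(x)+c^i_l:\ \text{star $i$ holds at $x$},\ j_i\ne l\}\in\R\cup\{\infty\}.
\]
Then $\beta_l(x)\le\theta_l(x)$. Call $(j,c)$ exceptional if it holds at $x$ and
$\beta_j(x)+c_l<\theta_l(x)$ for some $l\ne j$. Among $M+1$ stars, each $l$ accounts for at most one
exception. By Lemma \ref{lem:sample}, at cost $\log2$ we may assume that the exceptional stars have
measure at most $\eta/20$ at every point.

Fix the set of sample stars that hold, at cost $M\log2$. This determines the indices $l$ for which
$\theta_l$ is finite. For all these $l$, fix the first $i$ attaining the minimum. By Lemma
\ref{lem:lead}(i), applied with $t_i=-\beta_{j_i}(x)$, this costs at most $(n+M)\log2$. On the
remaining set we have $\theta_l=\beta_{\pi(l)}+\kappa_l$, with a fixed index $\pi(l)\ne l$ and a
constant $\kappa_l$. Hence the link $\beta_l-\beta_{\pi(l)}\le\kappa_l$ holds there. We leave
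$\pi(l)$ undefined when $\theta_l=\infty$.

Color $I$ red and blue at random, and keep the red indices $l$ for which $\pi(l)$ is blue or
undefined. The expected number kept is at least $n/4$. So there is $R\subset I$ with
$|R|=\lceil n/4\rceil$ and $\pi(R)\cap R=\emptyset$. We retain the links of the indices in $R$.

Now modify each star $(j,c)$. For every $l\in R\setminus\{j\}$ with $c_l<\infty$, replace the
inequality for $l$ by
\[
\beta_{\pi(l)}-\beta_j\le c_l-\kappa_l ,
\]
keeping the strongest inequality when several concern the same index. If $\pi(l)$ is undefined for
one such $l$, replace the whole star by a false star. If the old star holds at $x$ and is not
exceptional, then $\theta_l(x)\le\beta_j(x)+c_l$ for all $l\ne j$, so the new star holds at $x$.
Moreover, a certificate of the new star, together with the retained links, certifies the old star.

\emph{Step 2: removing $R$ as centers.} For a modified star $(j,c)$ with $j\in R$, put
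$h(x)=\max_{l\notin R}(\beta_l(x)-c_l)$. The star holds at $x$ exactly when $c_j\ge0$ and
$h(x)\le\beta_j(x)$. Given a new sample of $M$ stars and $j\in R$, let $\ell_j(x)$ be the maximum of
$h(x)$ over the sample stars with center $j$ that hold at $x$, with $\max\emptyset=-\infty$. Then
$\ell_j(x)\le\beta_j(x)$. Call a star with center $j\in R$ exceptional if it holds at $x$ and
$h(x)>\ell_j(x)$. Among $M+1$ stars there is at most one exception for each $j$. At cost $\log2$ we
may again assume that the exceptional measure is at most $\eta/20$.

Fix the set of sample stars that hold. Then $\ell_j=\max_{l\notin R}(\beta_l+b^j_l)$ for fixed
vectors $b^j$. For all $j$ with $\ell_j>-\infty$, fix the leading index $\pi'(j)\notin R$. These two
choices cost at most $(M+2n)\log2$, by Lemma \ref{lem:lead}(i). Now
$\ell_j=\beta_{\pi'(j)}-\kappa'_j$ with a constant $\kappa'_j$, and we retain the link
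$\beta_{\pi'(j)}-\beta_j\le\kappa'_j$.

Modify each star $(j,c)$ with $j\in R$ as follows. If $c_j<0$, replace it by a false star.
Otherwise, if $h\equiv-\infty$, replace it by a star with center outside $R$ and no finite entries.
In the remaining case, replace it by a false star if $\ell_j\equiv-\infty$, and by the star
\[
\beta_l-\beta_{\pi'(j)}\le c_l-\kappa'_j\qquad(l\notin R)
\]
if not. As before, the new star holds wherever the old one holds and is not exceptional. A
certificate of the new star, together with the retained links, certifies the old one.

\emph{Induction.} All stars now involve only $I\setminus R$, which has at most $3n/4$ elements. At
every remaining point, the stars that hold have measure at least $1-\xi-\eta/10$. We have retained at
most $2|R|$ links, and the cost so far is at most $C_0n/\eta$ for an absolute constant $C_0$. Apply
the induction hypothesis with $9\eta/10$ in place of $\eta$. There are at most $2n$ links in all,
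and the total cost is at most $(C_0+\frac56C)n/\eta$. It suffices to take $C=6C_0$.
\end{proof}

We now reduce arbitrary halfspaces to linear forms whose values lie in a polynomial range.

\begin{Lemma}\label{lem:linear}
Under the assumptions of Theorem \ref{thm:app}, at cost $\mathcal{O}_\eta(r\log\log(r+16))$ one can
find a map $Y$ from the remaining points to $\R^r$, a set $U_1$, and nonzero vectors $A(u)\in\R^r$,
$u\in U_1$, with the following properties. Put $L_u(x)=\ip{A(u)}{Y(x)}$. For every remaining $x$:
\begin{itemize}
\item[\textup{(a)}] $|L_u(x)|\le3r$ for all $u\in U_1$;
\item[\textup{(b)}] if $u\in U_1$ and $|L_u(x)|>1/4$, then $\sign\ip{u}{\phi(x)}=\sign L_u(x)$;
\item[\textup{(c)}] $\mu\{u\in U_1:|L_u(x)|\ge3/4\}\ge1-3\eta$.
\end{itemize}
\end{Lemma}
\begin{proof}
\emph{A basis.} Let $e_1,\dots,e_r$ be a basis of $\R^r$ with $\ip{e_l}{\phi(x)}\ne0$ for all $l$
and $x$. For a sample $S$, let $V_x(S)$ be the maximum of
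\[
\Big|\det\Big(\frac{v_1}{\ip{v_1}{\phi(x)}},\dots,\frac{v_r}{\ip{v_r}{\phi(x)}}\Big)\Big|
\]
over $v_1,\dots,v_r$ taken from $S$ and $e_1,\dots,e_r$. Call $u$ exceptional if adding it to $S$
increases $V_x$. Among $M+1$ vectors at most $r$ are exceptional, since each of them belongs to every
maximizing basis. Apply Lemma \ref{lem:sample} with $M=\lceil2r/\eta\rceil$. Then fix a maximizing
basis $v_1,\dots,v_r$ and the signs of $\ip{v_l}{\phi(x)}$. The cost is $\mathcal{O}_\eta(r)$.
After changing signs we have $z_l(x):=\ip{v_l}{\phi(x)}>0$. Write $u=\sum_la_l(u)v_l$, so that
$\ip{u}{\phi(x)}=\sum_la_l(u)z_l(x)$. By Cramer's rule, at every remaining $x$,
\begin{equation}\label{eq:cramer}
\mu\big\{u:\ |a_l(u)|z_l(x)\le|\ip{u}{\phi(x)}|\text{ for all }l\big\}\ge1-\eta .
\end{equation}

\emph{Leading terms.} Put $\beta_l=\log z_l$. Apply Lemma \ref{lem:lead}(ii) with
$b_l(u)=\log|a_l(u)|$ and $t=\beta$. We obtain indices $j(u)$, and we may assume
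$a_{j(u)}(u)\ne0$. Attach to $u$ the star with center $j=j(u)$ and
$c_l=\log|a_j(u)|-\log|a_l(u)|$. At every remaining point these stars hold with measure at least
$1-\eta$. Lemma \ref{lem:links} gives at most $2r$ links and a set $U_1$ with $\mu(U_1)\ge1-2\eta$
whose stars are certified. The cost is again $\mathcal{O}_\eta(r)$.

\emph{Clusters.} Let $\Lambda=1+\log(4r)$. The \emph{slack} of a link $\beta_l-\beta_j\le\kappa$ at
$x$ is $\kappa-\beta_l(x)+\beta_j(x)\ge0$. Call the link \emph{tight} if its slack is at most
$\Lambda$, and fix the set of tight links at cost $2r\log2$. The connected components of the
undirected graph of tight links on $\{1,\dots,r\}$ are called clusters. In each cluster choose a root
and a spanning tree, and let $o(l)$ be the root of the cluster of $l$. Fix the integers
\[
k_l=\lfloor\beta_l(x)-\beta_{o(l)}(x)\rfloor,\qquad l=1,\dots,r .
\]
Given the value at the parent of $l$ in the tree, $k_l$ has at most $\Lambda+3$ possible values. So
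this costs at most $r\log(\Lambda+3)$. Define
\[
Y_l(x)=e^{-k_l}z_l(x)/z_{o(l)}(x)\in[1,e).
\]

Let $u\in U_1$ and $j=j(u)$, and write $a_l=a_l(u)$. Define
$A_l(u)=a_le^{k_l}/(|a_j|e^{k_j})$ for $l$ in the cluster of $j$, and $A_l(u)=0$ otherwise. Put
$\omega(x)=|a_j|z_j(x)/Y_j(x)>0$. For $l$ in the cluster of $j$ we have
$a_lz_l/\omega=A_l(u)Y_l$. The star of $u$ is certified, so
$|A_l(u)Y_l|\le Y_j<e$, which gives (a).

If $l$ lies in another cluster and $a_l\ne0$, the walk from $l$ to $j$ contains a link that is not
tight. Hence $|a_l|z_l\le e^{-\Lambda}|a_j|z_j$ at every remaining point. It follows that
\begin{equation}\label{eq:remainder}
\Big|\frac{\ip{u}{\phi(x)}}{\omega(x)}-L_u(x)\Big|\le re^{1-\Lambda}=\frac14 ,
\end{equation}
which gives (b). Finally, if $u\in U_1$ belongs to the set in \eqref{eq:cramer}, then
$|\ip{u}{\phi(x)}|/\omega(x)\ge Y_j(x)\ge1$. By \eqref{eq:remainder}, $|L_u(x)|\ge3/4$. This
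proves (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:app}]
Start from Lemma \ref{lem:linear}. Call $u$ \emph{active} at $x$ if $u\in U_1$ and
$|L_u(x)|\ge3/4$, and then put $\widehat A(u)=A(u)/|L_u(x)|$. Given a sample $u_1,\dots,u_M$, call an
active $u$ exceptional unless
\[
\widehat A(u)=\sum_{i:\ u_i\text{ active}}\alpha_i\widehat A(u_i)\quad\text{for some $\alpha$ with }|\alpha|\le1 .
\]
Among $M+1$ elements at most $2r$ are exceptional. To see this, let $W$ be the matrix whose rows
$W_i$ are the vectors $\widehat A$ of the active elements, and let $P$ be the orthogonal projection
onto its column space. Since $PW=W$, an index with $P_{ii}\le1/2$ satisfies
\[
W_i=\sum_{k\ne i}\frac{P_{ik}}{1-P_{ii}}W_k,\qquad
\sum_{k\ne i}\frac{P_{ik}^2}{(1-P_{ii})^2}=\frac{P_{ii}}{1-P_{ii}}\le1 .
\]
Since $\operatorname{tr}P\le r$, at most $2r$ indices have $P_{ii}>1/2$.

Apply Lemma \ref{lem:sample} with $M=\lceil4r/\eta\rceil$, so that the exceptional measure is at most
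$\eta$. For each $i$, fix whether $u_i$ is active and, if it is, the power of two $\lambda_i$ with
$\lambda_i\le|L_{u_i}(x)|<2\lambda_i$. By (a), this costs at most $M\log\log_2(24r)$.

Define $Z(x)\in\R^M$ by $Z_i(x)=L_{u_i}(x)/\lambda_i$ for active $u_i$, and $Z_i(x)=0$ otherwise.
Then $|Z(x)|\le2\sqrt M$. Let $U_2$ be the set of $u\in U_1$ for which $A(u)$ lies in the span of the
active $A(u_i)$. For $u\in U_2$, let $\alpha(u)\ne0$ be the shortest vector, supported on the active
indices, with $A(u)=\sum_i\alpha_i(u)A(u_i)/\lambda_i$. This vector does not depend on $x$, and
$L_u(x)=\ip{\alpha(u)}{Z(x)}$. If $u$ is active and not exceptional at $x$, then $u\in U_2$ and
$|\alpha(u)|\le|L_u(x)|$. Thus, for every remaining $x$,
\begin{equation}\label{eq:good}
\mu\big\{u\in U_2:\ |L_u(x)|\ge\max\{3/4,|\alpha(u)|\}\big\}\ge1-4\eta .
\end{equation}

The matrix $\Sigma=\E_\mu[\one_{U_2}\,\alpha\alpha^{\top}/|\alpha|^2]$ has eigenvalues
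$\nu_1,\dots,\nu_M\ge0$ with sum at most one. The points $\Sigma^{1/2}Z(x)$ lie in an ellipsoid with
semi-axes $2\sqrt{M\nu_k}$. Let $\delta=\sqrt\eta/2$, and take a maximal set of these points with
pairwise distances greater than $\delta$. The balls of radius $\delta/2$ around them are disjoint,
and lie in the ellipsoid with semi-axes $(8M\nu_k+\delta^2/2)^{1/2}$. By comparing volumes and using
the inequality of arithmetic and geometric means, their number is at most
\[
\prod_{k=1}^M\big(2+32M\nu_k/\delta^2\big)^{1/2}\le\big(2+32/\delta^2\big)^{M/2}.
\]
So at cost $\mathcal{O}_\eta(r)$ we obtain a set $X'$ and a point $x_0\in X'$ with
$|\Sigma^{1/2}(Z(x)-Z(x_0))|\le\delta$ for all $x\in X'$.

Let $U_3$ be the set in \eqref{eq:good} for $x=x_0$. For $u\in U_3$, define
\[
s(u)=\sign L_u(x_0),\qquad q_u(y)=4\Big(\frac{\ip{A(u)}{y}}{L_u(x_0)}-1\Big)^2 .
\]
For $u\notin U_3$, put $s(u)=1$ and $q_u\equiv1$. If $u\in U_3$ and $q_u(Y(x))<1$, then $L_u(x)$ has
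sign $s(u)$ and $|L_u(x)|>3/8$. By (b), $\sign\ip{u}{\phi(x)}=s(u)$. This proves \eqref{eq:cert}.
Finally, $|L_u(x_0)|\ge|\alpha(u)|$ on $U_3$, so for all $x\in X'$,
\[
\E_\mu\,q_u(Y(x))\le4\eta+4\,|\Sigma^{1/2}(Z(x)-Z(x_0))|^2\le5\eta .
\]
Adding up the costs gives the stated bound on $|X'|$.
\end{proof}

\subsection{Statistical error}
Given $x$, we will generate $w$ one coordinate at a time, with a bias toward $x$. The bias changes
the conditional mean of $G_w(Y(x))$ through its inner product with a discrete gradient. We correct
the bias so that this inner product is never positive.

The gradient may be arbitrarily large or small, so a covering at a fixed scale would not control the
size of the correction. Here we use the idea of \cite{DJLLY}. The gradient is a polynomial in $Y$, so
its quantizations at \emph{all} scales can be counted at once by sign patterns.

\begin{Lemma}\label{lem:grad}
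Let $D:\R^r\to\R^n$ have polynomial coordinates of degree at most two, where $r+1\le n$, and let
$\tau\in(0,1)$. There is a function $\Psi:\{\pm1\}^n\to[0,\infty)$ with
\[
2^{-n}\sum_xe^{\Psi(x)/16}\le\Big(\frac{1000\,n}{\tau(r+1)}\Big)^{r+1}
\]
and the following property. For all $x\in\{\pm1\}^n$ and $y\in\R^r$, there is $b\in[-1,1]^n$ with
\[
\ip{b}{D(y)}\le0,\qquad|b-x|^2\le\Psi(x)+4\lceil\tau n\rceil .
\]
\end{Lemma}
\begin{proof}
Put $k=\lceil\tau n\rceil$. Given $y$, let $T$ be the set of the $k$ indices with the largest
$|D_i(y)|$, with ties broken by index, and let $t=\min_{i\in T}|D_i(y)|$. If $t=0$, put $v(y)=0$.
If $t>0$, put
\[
v_i(y)=0\quad(i\in T),\qquad v_i(y)=\tau\Big\lfloor\frac{D_i(y)}{\tau t}\Big\rfloor\quad(i\notin T).
\]
For $t>0$, the set $T$ and the vector $v(y)$ are determined by the signs of
\[
D_i(y)-t,\qquad D_i(y)+t,\qquad D_i(y)-m\tau t\quad(m\in\mathbb{Z},\ |m|\le\lceil1/\tau\rceil).
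\]
These are between $n$ and $7n/\tau$ polynomials of degree at most two in the $r+1$ variables
$(y,t)$. By Proposition \ref{prop:warren}, the set $\mathcal{V}$ of all vectors $v(y)$ has at most
$N=(305\,n/(\tau(r+1)))^{r+1}$ nonzero elements.

For $v\in\mathcal{V}$, the convex set $K_v=\{b\in[-1,1]^n:\ip{b}{v}\le0\}$ contains at least half of
the vertices of the cube. Put $\Psi(x)=\max_{v\in\mathcal{V}}\dist(x,K_v)^2$. By Proposition
\ref{prop:tal}, the mean of $e^{\Psi/16}$ is at most $1+2N$, which gives the first claim.

Given $x$ and $y$, take the point of $K_{v(y)}$ nearest to $x$, and replace its coordinates in $T$ by
$-\sign D_i(y)$. Call the result $b$. Then $|b-x|^2\le\Psi(x)+4k$. Since $v(y)$ vanishes on $T$, we
still have $\ip{b}{v(y)}\le0$. For $i\notin T$ we have $|D_i(y)-tv_i(y)|\le\tau t$, also when $t=0$.
Therefore
\[
\ip{b}{D(y)}\le-kt+t\ip{b}{v(y)}+n\tau t\le0 .\qedhere
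\]
\end{proof}

\begin{Theorem}\label{thm:sta}
For $\gamma,\eta\in(0,1)$ there are $c_0>0$ and $d_0$ such that the following holds for $d\ge d_0$.
Let $r\le c_0d$, let $X'\subset\{\pm1\}^d$ have at least $e^{-c_0d}2^d$ elements, and let
$Y:X'\to\R^r$. Let $G_w$, $w\in\{\pm1\}^d$, be polynomials of degree at most two on $\R^r$. Then
there is a random pair $(x,w)$, with $x$ uniform on $X'$, such that
\[
\mathcal{E}_{sta}\le0,\qquad\mathcal{E}_{mar}\le\eta .
\]
\end{Theorem}
\begin{proof}
Put $\rho=\gamma^{1/3}$ and $T=\lceil\rho d\rceil$, and define
\[
\kappa=\frac{(\rho^2-\gamma)^2}{2},\qquad A=\frac{16}{(1-\rho^2)(1-\rho)},\qquad
\tau=\frac{\eta\kappa e^{-A}}{6}.
\]
Choose $c_0\le\tau$ so small that, for large $d$ and all $r\le c_0d$,
\begin{equation}\label{eq:B}
r+1\le(1-\rho)d,\qquad(r+1)\log\frac{1000\,d}{\tau(r+1)}\le\tau d .
\end{equation}

\emph{Two processes.} Both processes first draw $x$ and then assign $T$ coordinates of $w$. In each
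step, let $h$ be the list of the coordinates assigned so far, together with their values. Let $F$ be
the set of free coordinates, and put $n=|F|\ge(1-\rho)d$. A vector $b\in[-1,1]^F$ is chosen, an index
$i\in F$ is drawn uniformly, and $w_i\in\{\pm1\}$ is drawn with mean $\rho b_i$. After $T$ steps the
remaining coordinates are filled with independent uniform signs.

Under the reference law $\mathbb{P}$, the point $x$ is uniform on the cube and $b=x_F$. Given $h$,
the vector $x_F$ is then uniform on $\{\pm1\}^F$. Given the order of the coordinates, the products
$w_ix_i$ are independent, and their sum has mean $\rho T\ge\rho^2d$. By Hoeffding's inequality,
\begin{equation}\label{eq:hoeffding}
\mathbb{P}[\ip{w}{x}<\gamma d]\le e^{-\kappa d}.
\end{equation}

To define the second law $\mathbb{Q}$, let $\E_h$ denote the uniform average over the vectors $w$
that agree with $h$, and put
\[
f_h(y)=\E_h\,G_w(y),\qquad D_h(y)=\big(\E_h[w_iG_w(y)]\big)_{i\in F}.
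\]
The gradient $D_h$ is a polynomial map of degree at most two, and it depends only on $h$. Let
$\Psi_h$ be the function that Lemma \ref{lem:grad} associates with it. Under $\mathbb{Q}$, the point
$x$ is uniform on $X'$, and $b$ is the vector that the lemma provides for $x_F$ and $y=Y(x)$.

\emph{The statistical error.} Assigning $w_i$ changes $f_h(Y(x))$ by $w_iD_h(Y(x))_i$. Under
$\mathbb{Q}$, given $x$ and $h$, the mean of this change is $\rho\ip{b}{D_h(Y(x))}/n\le0$. At the
start, $f_h(Y(x))$ is the uniform average of $G_{w'}(Y(x))$. After $T$ steps, it is the conditional
mean of $G_w(Y(x))$. Hence $\mathcal{E}_{sta}\le0$.

\emph{The margin error.} Let $K_t$ be the relative entropy of the law of $(x,h)$ after $t$ steps under
$\mathbb{Q}$, with respect to its law under $\mathbb{P}$. Then $K_0\le c_0d\le\tau d$. The relative
entropy between two random signs with means $m$ and $m_0$ is at most their $\chi^2$-divergence
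$(m-m_0)^2/(1-m_0^2)$. So the chain rule and Lemma \ref{lem:grad} give
\[
K_{t+1}-K_t\le\frac{\E_{\mathbb{Q}}|b-x_F|^2}{(1-\rho^2)n}
\le\frac{\E_{\mathbb{Q}}\Psi_h(x_F)+4(\tau d+1)}{(1-\rho^2)(1-\rho)d}.
\]
Under $\mathbb{P}$ the vector $x_F$ is uniform given $h$. By Lemma \ref{lem:grad} and \eqref{eq:B},
$\E_{\mathbb{P}}e^{\Psi_h(x_F)/16}\le e^{\tau d}$. Proposition \ref{prop:gibbs} then yields
$\E_{\mathbb{Q}}\Psi_h(x_F)\le16(K_t+\tau d)$. Consequently
\[
K_{t+1}\le K_t+\frac Ad\,(K_t+2\tau d+1),\qquad\text{and so}\qquad K_T\le e^A(3\tau d+1).
\]
Filling the last coordinates adds no relative entropy. By \eqref{eq:hoeffding} and Proposition
\ref{prop:gibbs},
\[
\mathcal{E}_{mar}\le\frac{e^A(3\tau d+1)+\log2}{\kappa d}
=\frac\eta2+\frac{e^A+\log2}{\kappa d},
\]
which is at most $\eta$ for large $d$.
\end{proof}

\subsection{Main results}
We can now combine the two estimates.

\begin{Theorem}\label{thm:main}
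For every $\gamma\in(0,1)$ and $\epsilon\in[0,1/2)$ there is $c=c(\gamma,\epsilon)>0$ such that, for
all sufficiently large $d$,
\[
\frac{c\,d}{\log\log d}\le\srank_\epsilon(\GHD^d_\gamma)\le\srank_\epsilon(\mathcal{H}^d_\gamma)\le d .
\]
\end{Theorem}
\begin{proof}
By \eqref{eq:trivial}, only the first inequality needs proof. Put $\eta=(1/2-\epsilon)/7$, and let
$C_\eta$ and $c_0$ be the constants of Theorems \ref{thm:app} and \ref{thm:sta}. Take
$c=c_0/(2C_\eta)$, and suppose that $r=\srank_\epsilon(\GHD^d_\gamma)<cd/\log\log d$. For large $d$,
\[
r\le c_0d,\qquad C_\eta\,r\log\log(r+16)\le c_0d .
\]
Let $\phi$ and $\mu_w$ be given by Lemma \ref{lem:minimax}, and let $\mu$ be the average of the
$\mu_w$. Theorem \ref{thm:app} gives a quadratic certificate with $\mathcal{E}_{app}\le5\eta$ on a
set $X'$ of at least $e^{-c_0d}2^d$ points. Apply Theorem \ref{thm:sta} to the polynomials
\eqref{eq:G}. It gives a pair $(x,w)$ with $\mathcal{E}_{sta}\le0$ and $\mathcal{E}_{mar}\le\eta$.
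Lemma \ref{lem:dec} now reads $7\eta\le6\eta$, a contradiction.
\end{proof}

The theorem also limits feature maps that use little randomness.

\begin{Corollary}\label{cor:seed}
Let $\phi$ be drawn from a distribution supported on $k$ maps into $\R^r$. Suppose that, for every
concept of $\GHD^d_\gamma$ and every distribution on the points where it is defined, the expected
error of the best halfspace after $\phi$ is at most $\epsilon<1/2$. Then
$kr\ge c(\gamma,\epsilon)\,d/\log\log d$ for large $d$.
\end{Corollary}
\begin{proof}
For each concept and distribution, one of the $k$ maps admits a halfspace with error at most
$\epsilon$. So the concatenation of the $k$ maps is an $\epsilon$-representation in $\R^{kr}$.
\end{proof}

\begin{Remark}
For fixed $\gamma$ and $\epsilon$, a random projection needs only a constant number of features
\cite{AV}. By Theorem \ref{thm:main}, a deterministic map needs $\Omega(d/\log\log d)$ features even
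to reach error $0.49$ at margin $0.99$. The saving achieved by random projection is therefore due to
the randomness, and tolerating errors does not by itself provide it.

The factor $\log\log d$ enters in exactly two places. In Lemma \ref{lem:linear} we fix the integers
$k_l$, and in the proof of Theorem \ref{thm:app} we fix the powers of two $\lambda_i$. Each time we
record, up to a constant factor, $\mathcal{O}(r)$ numbers that vary over a range polynomial in $r$.
All other steps cost $\mathcal{O}(r)$, and Theorem \ref{thm:sta} allows $r$ to be linear in $d$.
Hence a version of Theorem \ref{thm:app} with cost $\mathcal{O}_\eta(r)$ would give the lower bound
$\Omega(d)$. We conjecture that $\srank_\epsilon(\mathcal{H}^d_\gamma)=\Theta(d)$, but we have not
proved it.
\end{Remark}

\section{Conclusion and extension}
We have shown that the approximate sign-rank of large-margin halfspaces in $\R^d$ lies between
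$cd/\log\log d$ and $d$, for every fixed margin and every fixed error below $1/2$. The previous lower
bound was of order $\sqrt{d/\log d}$. The proof replaces halfspaces by quadratic majorants on a large
set of points, and controls the gradients of these majorants by counting sign patterns.

Three questions remain. The first is to remove the factor $\log\log d$. The second is to find the
correct dependence on $1/2-\epsilon$ and on $1-\gamma$, which we have not tried to optimize. The
third is to replace the final halfspace by a richer classifier, such as a polynomial threshold
function or a small $\mathrm{ReLU}^2$ network. The proof of Theorem \ref{thm:sta} applies to
polynomials of any fixed degree, so the missing ingredient there is an analogue of Theorem
\ref{thm:app}.

\end{document}
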